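\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}

\title[Frustrated Ising Models on Sparse Random Graphs]{Scaling Limits for Frustrated Ising Models on Sparse Inhomogeneous Random Graphs at All Temperatures and Applications}
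\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Ising models with antiferromagnetic or spin-glass couplings on inhomogeneous random graphs with bounded average degree and a positive semidefinite kernel. Our results hold at every temperature, including in the glassy phase. We first show that the Gibbs measure has a local weak limit, and deduce a joint central limit theorem (CLT) for the free energy. When the kernel and the external field do not vanish, we also prove that the overlap array converges in law to an ultrametric limit. On Erd\H os--R\'enyi graphs this identifies the quenched scaling limit of the centered spin field. None of these statements requires a perturbation of the Hamiltonian or a passage to subsequences. As applications, we obtain CLTs at every average degree for the maximum cut with continuous random weights, for the ground state energy of the Gaussian diluted spin glass, and for the logarithm of the number of independent sets.
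\end{abstract}
\maketitle

\section{Introduction}

A spin system on a random network is random twice: the network is sampled first, and the spins are sampled given the network. The basic questions are whether such a system has a limit as it grows, and how it fluctuates around that limit. For a graph $G=(V,E)$ with couplings $J_{uv}\in\R$ and fields $h_v\in\R$, the Ising model at inverse temperature $\beta>0$ is the measure
\begin{equation}\label{eq:model}
\mathbb P_\beta(\sigma)=\frac{e^{-\beta H_G(\sigma)}}{Z_G(\beta)},\qquad
H_G(\sigma)=-\sum_{uv\in E}J_{uv}\sigma_u\sigma_v-\sum_{v\in V}h_v\sigma_v,\qquad \sigma\in\{-1,1\}^V.
\end{equation}
We call $\log Z_G(\beta)$ the free energy.

For ferromagnets these questions are well understood. Fluctuations of the magnetization on graphs of growing degree were obtained in \cite{KLS,DebM}. Bhowal, Chatterjee and Mukherjee \cite{BCM} proved quenched Gaussian limits for the whole spin field on inhomogeneous random graphs, at high temperature and for average degree at least of order $N^{1/3}$. The free energy on such graphs is studied in \cite{MBCB,BM}. At bounded degree, the limiting free energy and Gibbs measure were found in \cite{DM,MMS}, a CLT for the magnetization in \cite{GGHP}, and the fluctuations of the free energy in \cite{CKRZZ}. The critical point is treated in \cite{PS}.

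Much less is known when the couplings are frustrated, as in the antiferromagnet or the Viana--Bray spin glass \cite{VB}. Correlation inequalities are then unavailable, and at low temperature the Gibbs measure is predicted to split into a hierarchy of states \cite{MP}. The free energy per vertex converges \cite{GT,BGT} and admits variational formulas \cite{PanS,CP}; see \cite{Pan26} for recent work on the M\'ezard--Parisi formula. Limit laws for its fluctuations are known at high temperature \cite{GT,Kos}, and CLTs for optimization problems are known under correlation decay \cite{Cao}. Structural results on the low-temperature Gibbs measure, such as \cite{PanS,PanH}, concern subsequential limits after a perturbation has been added to the Hamiltonian. The closest CLTs valid at all temperatures are those of Chen, Dey and Panchenko \cite{CDP} for fully connected spin glasses in a field, and of Chatterjee \cite{Cha} for the random field ferromagnet on $\mathbb Z^d$.

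Here we take up the questions of \cite{BCM,CKRZZ} for frustrated couplings, at bounded degree and with no restriction on the temperature. To our knowledge, the results are new in the glassy phase even for the Erd\H os--R\'enyi graph.

\subsection{Frustrated Ising Models on Inhomogeneous Random Graphs}

Let $\cX$ be a compact metric space of \emph{types}, and let $\mu$ be a probability measure on $\cX$ with full support. The vertices $i\in[N]$ have deterministic types $x_i$, which may depend on $N$, and $N^{-1}\sum_i\delta_{x_i}\to\mu$ weakly. The following model is that of \cite{BJR}, with couplings added.

\begin{defn}\label{def:graph}
Fix $c>0$, a symmetric kernel $W:\cX^2\to[0,1]$, a probability measure $\rho$ on $\R$, and a function $h:\cX\to\R$. In the graph $G_N$, each pair $i<j$ is joined independently with probability $cW(x_i,x_j)/N$. The edges receive independent couplings with law $\rho$, and vertex $i$ receives the field $h(x_i)$.
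\end{defn}

The choice $\cX=[0,1]$, $x_i=i/N$ gives the graphon model of \cite{BCM} with sparsity $c/N$. A finite $\cX$ gives a block model, and a single type with $W=1$ gives $G(N,c/N)$. We write $F_N(\beta)=\log Z_{G_N}(\beta)$. Brackets $\la\cdot\ra$ denote averages over independent samples $\sigma^1,\sigma^2,\ldots$ from the Gibbs measure, called \emph{replicas}. Their \emph{overlaps} are $R_{\ell,\ell'}=N^{-1}\sum_i\sigma_i^\ell\sigma_i^{\ell'}$.

\subsection{Summary of Results}

We assume that $W$ is positive semidefinite and that negative couplings are at least as likely as positive ones (Assumption \ref{ass}). For all $\beta$ and $c$ we prove the following.

\begin{itemize}
\item \textit{Local limit of the Gibbs measure.} The empirical law of the neighborhoods of $G_N$, decorated by the spins, converges in probability to a deterministic limit (Theorem \ref{thm:local}).

\item \textit{Multivariate CLT for the free energy.} The ratio $\Var F_N(\beta)/N$ has a positive limit, and $F_N(\beta)$ is asymptotically normal, jointly over finitely many temperatures (Theorem \ref{thm:clt}).

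\item \textit{Limit of the overlaps.} If $W$ and $h$ do not vanish, the overlap array converges in law. The limit satisfies all the Ghirlanda--Guerra identities and is ultrametric (Theorem \ref{thm:overlap}).

\item \textit{Limit of the empirical spin field.} On $G(N,c/N)$ with $h\neq0$, the quenched law of the centered spin field converges in distribution to a random measure, described by Gaussian fields whose covariance is given by the limiting overlaps (Theorem \ref{thm:field}).

\item \textit{Applications to optimization and counting.} The CLT extends to ground states when the couplings are continuous (Theorem \ref{thm:ground}), and to the hard-core and antiferromagnetic Potts models (Theorem \ref{thm:count}).
\end{itemize}

The proofs have three steps, and use no formula for the free energy.

First, we perturb the Hamiltonian by $\eps$ times a local statistic. Two systems with perturbations $\eps$ and $-\eps$ can be merged by the interpolation method \cite{FL,GT,PT,BGT}. In the merged system the perturbation has random signs, so its effect is $O(\eps^2)$. Together with convexity in $\eps$, this forces the statistic to converge. Combining convexity with a one-sided bound is also the idea behind the differentiability of the Parisi formula \cite{Tal,Pan08}, and a related concavity in the degree distribution appears in \cite{Sal}.

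Second, a sparse random graph contains linearly many copies of every finite tree. Paths inside these trees simulate infinitely many values of a coupling or a field, much as stretching does in the study of the Tutte polynomial \cite{JVW}. By analytic continuation, the local limit then determines the expected effect of attaching a tree with arbitrary couplings.

Third, we expose the edges in random order. The variance becomes an integral of conditional expectations of the effect of adding one edge, in the spirit of \cite{CDP,Cha}. We show that each such conditional expectation is close to a function of a bounded neighborhood of the edge, although the effect itself need not be. The CLT follows.

\subsection{Asymptotic Notation}

The letter $C$ denotes a finite constant that does not depend on $N$ and may change from line to line. We write $o_P(a_N)$ for a random quantity whose ratio to $a_N$ tends to zero in probability. Statements that involve spins refer to the joint law of the graph and the replicas.

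\subsection{Preliminaries}

A \emph{marked graph} has types on its vertices and couplings on its edges. Two finite marked graphs are close if some isomorphism between them changes every mark by a small amount. Let $B_r(v)$ be the marked graph, rooted at $v$, formed by $v$ and all edges with an endpoint at distance less than $r$ from $v$.

Let $\cT(c)$ be the following random rooted tree. The root $o$ has type drawn from $\mu$. The types of the children of a vertex of type $x$ form a Poisson process of intensity $cW(x,y)\mu(\dd y)$, and the couplings are independent with law $\rho$. It is standard that the empirical law of the balls $B_r(v)$ in $G_N$ converges in probability to the law of $B_r(o)$ in $\cT(c)$ \cite{BJR,vdH}. For $c<1$ this tree is almost surely finite.

For a function $g$ of a Poisson process $\Pi$ with finite intensity $\nu$, put $D_eg=g(\Pi+\delta_e)-g(\Pi)$. We use three standard facts \cite{LP}:
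\begin{itemize}
\item the Mecke formula, by which the expected sum of $g(e_1,\ldots,e_k,\Pi)$ over distinct points $e_1,\ldots,e_k$ of $\Pi$ equals $\int\E g(e_1,\ldots,e_k,\Pi+\sum_i\delta_{e_i})\,\dd\nu^{\otimes k}$;
\item the Poincar\'e inequality $\Var g\le\int\E(D_eg)^2\nu(\dd e)$;
\item the formula $\frac{\dd}{\dd s}\E_sg=\int\E_sD_eg\,(\nu_1-\nu_0)(\dd e)$ for the intensity $(1-s)\nu_0+s\nu_1$.
\end{itemize}

\begin{assumption}\label{ass}
The following conditions hold throughout.
\begin{enumerate}
\item The functions $W$ and $h$ are continuous, and $W\not\equiv0$. The kernel $W$ is positive semidefinite, meaning that every matrix $(W(y_i,y_j))_{i,j\le n}$ is.
\item We have $\rho\neq\delta_0$, $\int J^2\rho(\dd J)<\infty$, and $\rho(B)\le\rho(-B)$ for all Borel $B\subset(0,\infty)$.
\end{enumerate}
\end{assumption}

\section{Main Results}

\subsection{A Local Limit for the Gibbs Measure}

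\begin{thm}\label{thm:local}
For every $\beta>0$ there is a random spin configuration $\sigma^\cT$ on $\cT(c)$ such that, for every $r$ and every bounded continuous function $f$ of a rooted marked graph with spins,
\[
\frac1N\sum_{v=1}^Nf\bigl(B_r(v),\sigma\bigr)\xrightarrow{P}\E f\bigl(B_r(o),\sigma^\cT\bigr).
\]
In particular, $N^{-1}\sum_ig(x_i)\sigma_i$ converges in probability to a constant for every continuous $g$.
\end{thm}

The proof is in Section \ref{sec:local}.

\begin{example}[Couplings]
Assumption \ref{ass}(2) covers the antiferromagnet $\rho=\delta_{-1}$, the symmetric Viana--Bray models, the $\pm1$ model with $\rho(\{1\})\le\frac12$, and Gaussian couplings with nonpositive mean.
\end{example}

\begin{example}[Block and rank-one kernels]
Assumption \ref{ass}(1) covers the two-block model with value $p>0$ within blocks and $q\le p$ between blocks. It also covers $W(x,y)=g(x)g(y)$ for every continuous $g:\cX\to[0,1]$ that is not identically zero.
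\end{example}

\subsection{A Multivariate CLT for the Free Energy}

\begin{thm}\label{thm:clt}
Let $\beta_1,\ldots,\beta_k>0$. The limits $\Sigma_{ab}=\lim_NN^{-1}\Cov(F_N(\beta_a),F_N(\beta_b))$ exist, $\Sigma_{aa}>0$ for every $a$, and
\[
\frac1{\sqrt N}\bigl(F_N(\beta_a)-\E F_N(\beta_a)\bigr)_{a\le k}\xrightarrow{d}\mathcal N_k(0,\Sigma).
\]
The Gaussian convergence holds jointly with that of $\sum_{e}g(J_e)$, centered and scaled in the same way, for any continuous $g$ with $|g(J)|\le C(1+|J|)$.
\end{thm}

The proof is in Section \ref{sec:clt}. It expresses the limiting variance as $\int_0^1\lim_rv_r(t)\,\dd t$, with $v_r(t)$ given by \eqref{eq:vr}.

\begin{example}[Viana--Bray model]
Take $W=1$, $h=0$ and $\rho$ symmetric. When $c\int\tanh^2(\beta J)\rho(\dd J)<1$, the fluctuations of order $\sqrt N$ come entirely from $\sum_e\log\cosh(\beta J_e)$ \cite{GT,Kos}. Theorem \ref{thm:clt} shows that $F_N(\beta)$ stays asymptotically normal at and beyond this threshold. It also shows that the remainder $F_N(\beta)-\sum_e\log\cosh(\beta J_e)$ has a Gaussian limit, possibly degenerate, on the scale $\sqrt N$.
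\end{example}

\subsection{A Limit for the Overlap Array}

\begin{thm}\label{thm:overlap}
Suppose that $W$ and $h$ vanish nowhere. For every $\beta>0$ the overlap array converges in distribution to an array $R^\infty$. For all $n,p\ge1$ and all continuous functions $f$ of $(R^\infty_{\ell,\ell'})_{\ell,\ell'\le n}$,
\begin{equation}\label{eq:GG}
n\,\E\bigl[f\,(R^\infty_{1,n+1})^p\bigr]=\E f\;\E(R^\infty_{1,2})^p+\sum_{\ell=2}^n\E\bigl[f\,(R^\infty_{1,\ell})^p\bigr].
\end{equation}
Almost surely $R^\infty_{1,2}\ge0$ and $R^\infty_{1,2}\ge\min(R^\infty_{1,3},R^\infty_{2,3})$. The law of $R^\infty$ is determined by the law $\zeta$ of $R^\infty_{1,2}$.
\end{thm}

The proof is in Section \ref{sec:overlap}. The identities \eqref{eq:GG} are those of Ghirlanda and Guerra \cite{GG}. They are usually enforced by adding a perturbation to the Hamiltonian, which preserves the limiting free energy but may change the overlaps. Here they hold for the model \eqref{eq:model} itself.

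\subsection{A Distributional Limit for the Empirical Spin Field}

Consider $G(N,c/N)$ with a constant field $h\ne0$. By Theorem \ref{thm:local}, $\bar\sigma=N^{-1}\sum_i\sigma_i$ converges in probability to a constant $m$. We study the centered version of the spin field of \cite{BCM},
\[
\eta_N=\frac1{\sqrt N}\sum_{i=1}^N(\sigma_i-\bar\sigma)\,\delta_{i/N}.
\]
Let $\mathsf c_0=1$ and $\mathsf c_k(x)=\sqrt2\cos(\pi kx)$. For $s>1/2$ we regard $\eta_N$ as an element of the Sobolev space $H^{-s}$, whose squared norm is $\sum_k(1+\pi^2k^2)^{-s}\eta(\mathsf c_k)^2$.

Given $R^\infty$, let $(g_k^\ell)_{\ell\ge1}$, for $k\ge1$, be independent centered Gaussian sequences with covariance $R^\infty_{\ell,\ell'}-m^2$. Put $\eta^\ell=\sum_{k\ge1}g_k^\ell\mathsf c_k$. The sequence $(\eta^\ell)$ is exchangeable, so it is i.i.d.\ given a random probability measure $\mathcal M$ on $H^{-s}$.

\begin{thm}\label{thm:field}
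Let $\beta>0$ and $s>1/2$. The fields $(\eta_N^\ell)_{\ell\le n}$ of $n$ replicas converge in distribution to $(\eta^\ell)_{\ell\le n}$ in $(H^{-s})^n$. The conditional law of $\eta_N$ given the marked graph $G_N$ converges in distribution to $\mathcal M$.
\end{thm}

The proof is in Section \ref{sec:field}. If $\zeta=\delta_q$, then $\mathcal M$ is the law of $\sqrt{q-m^2}\,\xi_0+\sqrt{1-q}\,\xi$ given $\xi_0$, where $\xi_0$ and $\xi$ are independent white noises with the constant mode removed. In general, $\mathcal M$ records the hierarchy of states.

\begin{remark}[Scope]
We do not compute $\Sigma$ or $\zeta$ in closed form. Ferromagnetic couplings and indefinite kernels are excluded by Assumption \ref{ass}. Theorems \ref{thm:local} and \ref{thm:clt} allow $h=0$, but our proofs of Theorems \ref{thm:overlap} and \ref{thm:field} do not. The fluctuations of $\bar\sigma$ itself are not treated.
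\end{remark}

\section{Applications to Combinatorial Optimization and Counting}

We say that a sequence $Y_N$ \emph{satisfies a nondegenerate CLT} if $N^{-1}\Var Y_N\to\varsigma^2\in(0,\infty)$ and $N^{-1/2}(Y_N-\E Y_N)\xrightarrow{d}\mathcal N(0,\varsigma^2)$.

\subsection{Ground States and Maximum Cuts}

The CLTs of \cite{Cao} apply to optimization problems whose solutions can be approximated locally. The next result needs no such property.

\begin{thm}\label{thm:ground}
Suppose that $\supp\rho$ is an interval containing $0$, and that $\rho$ has a bounded density which is positive almost everywhere on this interval. Then $\min_\sigma H_{G_N}(\sigma)$ satisfies a nondegenerate CLT for every $c>0$. If also $\supp\rho\subset(-\infty,0]$, the same holds for the maximum weight of a cut of $G_N$ with edge weights $|J_e|$.
\end{thm}

This includes Gaussian couplings, and uniform or exponential cut weights. The proof is in Appendix \ref{sec:ground}. It uses the density in an essential way, and does not cover the unweighted maximum cut.

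\subsection{Independent Sets and Colorings}

\begin{thm}\label{thm:count}
For all $c,\lambda,\beta>0$ and all integers $q\ge2$, both
\[
\log\sum_{I\text{ independent in }G_N}\lambda^{|I|}
\qquad\text{and}\qquad
\log\sum_{\sigma\in[q]^N}\exp\Bigl(-\beta\sum_{uv\in E(G_N)}\mathbf 1\{\sigma_u=\sigma_v\}\Bigr)
\]
satisfy a nondegenerate CLT. In particular, so does the logarithm of the number of independent sets of $G(N,c/N)$.
\end{thm}

The proof is in Appendix \ref{sec:count}.

\section{Proofs of the Main Results}

When only one temperature is involved, we absorb $\beta$ into $\rho$ and $h$ and take $\beta=1$. This preserves Assumption \ref{ass}. Adding an edge with coupling $J$ then changes the free energy by at most $|J|$.

\subsection{The Poisson Model}\label{sec:poisson}

A \emph{vertex sequence} is a sequence of finite sets $V_N$ with types such that $N^{-1}\sum_{v\in V_N}\delta_{x_v}\to\mu$. Deleting boundedly many vertices from each $V_N$ gives another vertex sequence. Hence a convergence that holds for all vertex sequences, with a common limit, is uniform over such deletions: delete the worst set for each $N$.

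Let $\nu_N$ be the measure on triples $e=(u,v,J)\in V_N^2\times\R$ with weight $\frac c{2N}W(x_u,x_v)\rho(\dd J)$. Let $G$ be a Poisson process of pairs $(e,s)$ with intensity $\nu_N(\dd e)\,\dd s$, where $s\in[0,1]$. We regard $G$ as an undirected marked multigraph, possibly with loops. The \emph{time} $s$ is an extra edge mark which does not enter the Hamiltonian. Let $G_t$ consist of the edges with time at most $t$.

For $V_N=[N]$, we compare $G$ with the graph $G_N$ of Definition \ref{def:graph} in two ways.
\begin{enumerate}
\item[(P1)] The probability that $G$ is simple is bounded below. Given this event, pairs are joined independently with probabilities $p_{ij}/(1+p_{ij})$, where $p_{ij}=cW(x_i,x_j)/N$. The squared Hellinger distance from the law of $G_N$ is $O(\sum p_{ij}^3)=O(1/N)$.
\item[(P2)] We can couple $G$ and $G_N$ independently over pairs, so that they differ at a given pair with probability $O(N^{-2})$ and at a given loop with probability $O(N^{-1})$. The sum of $1+|J_e|$ over their symmetric difference is then bounded in $L^2$.
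\end{enumerate}
By (P1) and (P2) respectively, it suffices to prove Theorems \ref{thm:local} and \ref{thm:clt} for $G$.

Finally, a square-integrable function $g(G)$ that does not depend on the times has the martingale representation \cite{LP11}
\begin{equation}\label{eq:mart}
\begin{gathered}
g-\E g=\iint\E[D_eg\mid G_{s-}]\,\bigl(G(\dd e,\dd s)-\nu_N(\dd e)\dd s\bigr),\\
\Var g=\int_0^1\!\!\int\E\bigl[\E[D_eg\mid G_s]^2\bigr]\nu_N(\dd e)\,\dd s.
\end{gathered}
\end{equation}

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:local}

An \emph{embedding} $\iota$ of a finite tree $\tau$ in $G$ is an injection of its vertices, together with a choice of a corresponding edge of $G$ for each edge of $\tau$. It pulls back marks and spins to $\tau$. For $U\subset V(\tau)$, we call $\iota$ \emph{$U$-closed} if no edge of $G$ outside its image meets $\iota(U)$. For a bounded continuous function $f$ of the marks and spins on $\tau$, put
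\[
X_N(\tau,U,f)=\frac1N\sum_{\iota\ U\text{-closed}}f(\iota,\sigma).
\]

\begin{prop}\label{prop:trees}
$X_N(\tau,U,f)$ converges in $L^1$ to a constant that does not depend on the vertex sequence.
\end{prop}

\begin{proof}
\textit{Step 1: a perturbed free energy.} Fix $\alpha\in(0,1)$ with $\alpha c<1$. Color each edge of $G$ red with probability $\alpha$, independently, and blue otherwise. Fix also an integer $L$.

A \emph{base} is a finite marked multigraph $\cB$, and $|\cB|$ is its number of vertices. If a component $K$ of $\cB$ is a tree with at most $L$ vertices, let $O_K(\sigma)$ be the sum of $f(\iota,\sigma)$ over all embeddings of $\tau$ in $K$. Otherwise let $O_K=0$. Then $|O_K|\le C_0$ for a constant $C_0=C_0(\tau,f,L)$. For real numbers $\mathbf e=(\eps_K)_K$, define
\[
\Phi(\cB,\mathbf e)=\E\log\sum_\sigma\exp\Bigl(-H_{\cB\cup G'}(\sigma)+\sum_K\eps_KO_K(\sigma)\Bigr).
\]
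Here $G'$ is a Poisson graph on the vertices of $\cB$, with intensity $\frac{(1-\alpha)c}{2|\cB|}W(x_u,x_v)\rho(\dd J)$ for each ordered pair. Write $\varphi(\cB,\eps)=\Phi(\cB,\mathbf e)/|\cB|$ when all $\eps_K$ equal $\eps$. This function is convex and $C_0$-Lipschitz in $\eps$.

A sequence of bases $\cB_m$ with $|\cB_m|\to\infty$ is \emph{regular} if two conditions hold. The component of a uniform vertex converges in law to the finite tree $\cT(\alpha c)$, with independent uniform times on its edges, and
\[
\frac1{|\cB_m|}\sum_{e\in\cB_m}|J_e|\longrightarrow\frac{\alpha c}2\int|J|\,\dd\rho\iint W\,\dd\mu\,\dd\mu .
\]
Every subsequence of the red graphs has a further subsequence that is almost surely regular. A regular sequence with a sign $s_K=\pm1$ on each component is \emph{balanced} if, in the limit, the sign of the component of a uniform vertex is uniform and independent of that component.

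\smallskip
\textit{Step 2: the main inequality.} Let $\cA_m,\cA_m',\cB_m$ be regular, with $|\cA_m|+|\cA'_m|=o(|\cB_m|)$. We claim that
\begin{equation}\label{eq:key}
\tfrac12\varphi(\cA_m,\eps)+\tfrac12\varphi(\cA'_m,-\eps)\le\varphi(\cB_m,0)+\tfrac12C_0^2\eps^2+o(1).
\end{equation}
Let $\cB'_m$ be the disjoint union of $\lfloor|\cB_m|/(2|\cA_m|)\rfloor$ copies of $\cA_m$, with all signs $+$, and $\lfloor|\cB_m|/(2|\cA'_m|)\rfloor$ copies of $\cA_m'$, with all signs $-$. Call these signs $\mathbf s'$. This sequence is balanced, and $|\cB'_m|/|\cB_m|\to1$. Apply the interpolation bound of Lemma \ref{lem:interp}. The correction $\Gamma(\cB)/|\cB|$ in that lemma has the same limit along all regular sequences. Hence the left side of \eqref{eq:key} is at most $\Phi(\cB_m',\eps\mathbf s')/|\cB_m|+o(1)$.

Now put independent uniform signs $\mathbf s$ on the components of $\cB_m$. By the weak law of large numbers, every subsequence has a further subsequence that is almost surely balanced. Lemma \ref{lem:cont} and bounded convergence give $\Phi(\cB'_m,\eps\mathbf s')=\E_{\mathbf s}\Phi(\cB_m,\eps\mathbf s)+o(|\cB_m|)$. By Jensen's inequality,
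\begin{equation}\label{eq:signs}
\E_{\mathbf s}\Phi(\cB_m,\eps\mathbf s)-\Phi(\cB_m,0)\le\E\log\Bigl\la\prod_K\cosh(\eps O_K)\Bigr\ra\le\tfrac12C_0^2\eps^2|\cB_m|.
\end{equation}
This proves \eqref{eq:key}.

Subsequences of regular sequences are regular, so the size condition can always be arranged by thinning $(\cB_m)$. Taking $\eps=0$ and $\cA'_m=\cA_m$ gives $\limsup\varphi(\cA_m,0)\le\liminf\varphi(\cB_m,0)$ for any two regular sequences. Thus $\varphi(\cdot,0)$ has a common finite limit $\varphi_0$ along all of them.

Let $\bar\varphi(\eps)$ be the supremum of $\limsup_m\varphi(\cA_m,\eps)$ over all regular sequences. It is convex, $\bar\varphi(0)=\varphi_0$, and \eqref{eq:key} gives $\bar\varphi(\eps)+\bar\varphi(-\eps)\le2\varphi_0+C_0^2\eps^2$. Therefore $y=\bar\varphi'(0)$ exists, and
\[
\bar\varphi(\eps)\le\varphi_0+\eps y+C_0^2\eps^2\qquad\text{for all }\eps\in\R.
\]

Take the red graph as the base. The blue intensity differs from that of $G'$ by a factor $1+o(1)$, which changes expected free energies by $o(N)$. Given the red graph, the perturbed free energy has variance $O(N)$ by the Poincar\'e inequality. It follows that
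\[
\frac1N\log\Bigl\la\exp\Bigl(\eps\sum_KO_K\Bigr)\Bigr\ra\le\eps y+C_0^2\eps^2+o_P(1).
\]
Markov's inequality, with small $\eps$ of both signs, shows that $N^{-1}\sum_KO_K\to y$ in probability. This variable is bounded, so it also converges in $L^1$.

\smallskip
\textit{Step 3: the case $U=\emptyset$.} Let $X_N^{\rm red}$ be the part of $X_N(\tau,\emptyset,f)$ coming from embeddings whose edges are all red. It differs from $N^{-1}\sum_KO_K$ only through red components that contain a cycle or have more than $L$ vertices. By the Mecke formula and domination by a subcritical branching process, the $L^1$ norm of the difference tends to zero as $N\to\infty$ and then $L\to\infty$. So $X_N^{\rm red}$ converges in $L^1$ to a constant. The same then holds for
\[
X_N(\tau,\emptyset,f)=\alpha^{-|E(\tau)|}\,\E[X_N^{\rm red}\mid G,\sigma].
\]

\smallskip
\textit{Step 4: general $U$.} Let $D(\iota)$ count the edges outside the image of $\iota$ that meet $\iota(U)$. The Bonferroni inequalities give
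\[
\Bigl|\mathbf 1\{D=0\}-\sum_{k<M}(-1)^k\binom Dk\Bigr|\le\binom DM .
\]
By the Mecke formula, $N^{-1}\E\sum_\iota\binom{D(\iota)}M\le C(2c|U|)^M/M!$ for large $N$. For fixed $k$, consider $N^{-1}\sum_\iota f\binom{D(\iota)}k$. The terms in which the image of $\iota$ and the $k$ chosen edges do not form a tree contribute $O(1/N)$ in $L^1$. The remaining terms form a fixed linear combination of the $X_N(\tau',\emptyset,f)$, where $\tau'$ is obtained by attaching $k$ leaves to $U$. Apply Step 3 and let $M\to\infty$.
\end{proof}

To deduce Theorem \ref{thm:local}, let $\tau$ be a rooted tree of depth at most $r$, and let $U$ be its set of vertices at depth less than $r$. The $U$-closed embeddings that send the root to $v$ are exactly the isomorphisms from $\tau$ to $B_r(v)$. By Proposition \ref{prop:trees}, the contribution of each shape $\tau$ to $N^{-1}\sum_vf(B_r(v),\sigma)$ converges. By local convergence of $G$, the marked balls are tight, and finitely many tree shapes account for all but an arbitrarily small fraction of them. The limits therefore define probability laws, consistent in $r$, whose graph marginals are those of $\cT(c)$. These laws define $\sigma^\cT$. \qed

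\subsection{Attaching a Tree to the Graph}\label{sec:gadget}

A \emph{gadget} is a finite tree $\tau$ with at least one edge and the following data. Each vertex $u$ has a type $x_u$, a field $y_u\in\R$ and an \emph{openness} $a_u\in[0,1]$. Each edge $uv$ has a real coupling and satisfies $W(x_u,x_v)>0$. A vertex with $a_u=0$ is \emph{closed}. The gadget is \emph{natural} if $y_u=h(x_u)$ for all $u$ and all couplings lie in $\supp\rho$.

To form $G\oplus\tau$, take the disjoint union of $G$ and $\tau$. Then join each $u\in\tau$ to each $j\in V_N$ by an independent Poisson set of edges with intensity $a_u\frac cNW(x_u,x_j)\rho(\dd J)$.

A \emph{test sequence} consists of $t\in[0,1)$, $n\ge1$, and measurable functions $\Xi=\Xi_N(G_t,\sigma^1,\ldots,\sigma^n)$ of $G_t$ and of the replicas restricted to $V_N$. We require that $|\Xi|\le1$ and that changing one spin changes $\Xi$ by at most $C/N$. We call $\tau$ \emph{good} if for every function $O$ of the spins on $\tau$ there is a number $\Lambda(\tau,O)$ such that
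\begin{equation}\label{eq:good}
\E\bigl\la\Xi\,O(\sigma^1)\bigr\ra_{G\oplus\tau}-\Lambda(\tau,O)\,\E\la\Xi\ra_G\longrightarrow0
\end{equation}
for every vertex sequence and every test sequence.

For a fixed shape, the first term of \eqref{eq:good} is equicontinuous in the data of $\tau$, uniformly in $N$. Indeed, it is Lipschitz in the couplings and fields, and the law of the joining edges is uniformly continuous in total variation. Hence $\Lambda$ is continuous, and \eqref{eq:good} is uniform on compact sets of good gadgets.

\begin{lemma}\label{lem:natural}
Every natural gadget is good.
\end{lemma}

\begin{proof}
Let $U=V(\tau)$, and let $\mathbf m$ denote the types and couplings of $\tau$. Put $d_N(x)=\frac cN\sum_jW(x,x_j)$, which converges uniformly to $d(x)=c\int W(x,y)\mu(\dd y)$. For $\mathbf k=(k_u)_{u\in U}$, let $\tau_{\mathbf k}$ be $\tau$ with $k_u$ new leaves at each $u$, and let $u(l)$ be the neighbor of the new leaf $l$. Define
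\[
I_N(\mathbf m,G)=\sum_{(j_l)}\int\bigl\la\Xi\,O(\sigma^1)\bigr\ra\prod_l\frac cNW(x_{u(l)},x_{j_l})\,\rho(\dd J_l).
\]
Here each $j_l$ ranges over $V_N$. The bracket refers to the disjoint union of $G$ and $\tau$, with $u(l)$ joined to $j_l$ by an edge of coupling $J_l$. Expanding over the numbers of joining edges gives
\[
\E\la\Xi O\ra_{G\oplus\tau}=e^{-\sum_ua_ud_N(x_u)}\sum_{\mathbf k}\prod_u\frac{a_u^{k_u}}{k_u!}\;\E I_N(\mathbf m,G).
\]
Since $|I_N|\le\|O\|_\infty(2c)^{\sum_uk_u}$ for large $N$, it suffices to treat one $\mathbf k$. The function $I_N$ is equicontinuous in $\mathbf m$, uniformly in $N$ and $G$.

Let $\psi\ge0$ be a continuous function of $\mathbf m$ with compact support. Let $\vartheta\ge0$ be continuous on $[0,1]$, vanishing on $[0,t]$, with $\int\vartheta=1$. Put $Y_N=X_N(\tau_{\mathbf k},U,f)$, where $f=\psi(\mathbf m)\,O(\sigma^1)\prod_{e\in\tau_{\mathbf k}}\vartheta(s_e)$. By Proposition \ref{prop:trees}, $Y_N$ converges in $L^1$ to a constant $y_\psi$, so
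\begin{equation}\label{eq:factor}
\E\la\Xi Y_N\ra_G-y_\psi\E\la\Xi\ra_G\longrightarrow0.
\end{equation}
The constant $y_\psi=\lim\E\la Y_N\ra$ does not depend on $\vartheta$, because the times are independent of everything else.

We compute the first term of \eqref{eq:factor} by the Mecke formula. This adds the edges of an embedded copy of $\tau_{\mathbf k}$ to $G$. Their times exceed $t$, so $G_t$ is unchanged. The copy is $U$-closed exactly when the vertices $\iota(U)$ were isolated in $G$. In that case we may replace them in the copy by new vertices of the same types, which changes $\Xi$ by $O(1/N)$. Dropping the injectivity of $\iota$ also costs $O(1/N)$. Therefore
\[
\E\la\Xi Y_N\ra_G=\E\int\psi(\mathbf m)I_N(\mathbf m,G)\,\pi_N(\dd\mathbf m)+O(1/N),
\]
where
\[
\pi_N(\dd\mathbf m)=\prod_{uv\in E(\tau)}cW(x_u,x_v)\rho(\dd J_{uv})\prod_{u\in U}\mu_N^{\rm iso}(\dd x_u),
\qquad
\mu^{\rm iso}_N=\frac1N\sum_{j\text{ isolated in }G}\delta_{x_j}.
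\]
In probability, $\mu_N^{\rm iso}$ converges to $e^{-d(x)}\mu(\dd x)$. So $\pi_N$ converges to a deterministic measure $\pi$, whose support contains the marks of every natural gadget of this shape. By equicontinuity we may replace $\pi_N$ by $\pi$.

Now choose $\psi$ supported within distance $\delta$ of the given $\mathbf m$, with $\int\psi\,\dd\pi=1$. By \eqref{eq:factor} and equicontinuity,
\[
\limsup_N\bigl|\E I_N(\mathbf m,G)-y_\psi\E\la\Xi\ra_G\bigr|\longrightarrow0\qquad\text{as }\delta\to0.
\]
The case $\Xi=1$ shows that $y_\psi$ converges as $\delta\to0$. Its limit depends on neither the test sequence nor the vertex sequence, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:vitali}
Let $\tau(z)$ be a gadget in which one coupling or one field equals $z$ and all other data are fixed. If $\tau(z)$ is good for $z$ in a bounded infinite subset of $\R$, then it is good for all $z\in\R$.
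\end{lemma}

\begin{proof}
Let $P$ be the function of the spins that multiplies $z$, so $|P|\le1$. Then
\[
A_N(z):=\E\la\Xi O\ra_{G\oplus\tau(z)}=\E\,\frac{\bigl\la\Xi\,O(\sigma^1)\prod_{\ell\le n}e^{zP(\sigma^\ell)}\bigr\ra_{G\oplus\tau(0)}}{\la e^{zP}\ra^n_{G\oplus\tau(0)}}.
\]
On the strip $|\operatorname{Im}z|<\pi/4$ we have $\operatorname{Re}e^{zP}\ge2^{-1/2}|e^{zP}|$. So $A_N$ is analytic there and bounded by $2^{n/2}\|O\|_\infty$. For $\Xi=1$, Vitali's theorem shows that $A_N$ converges on the strip to an analytic function $\Lambda(z)$. It is determined by its values on the given set, so it does not depend on the vertex sequence. For general $\Xi$, apply Vitali's theorem to $A_N(z)-\Lambda(z)\E\la\Xi\ra_G$.
\end{proof}

\begin{prop}\label{prop:good}
Every gadget such that $y_u=0$ whenever $h(x_u)=0$ is good, whatever its couplings.
\end{prop}

\begin{proof}
Fix $J_0\in\supp\rho\setminus\{0\}$. Since $W(x,y)^2\le W(x,x)W(y,y)$, every vertex $u$ of a gadget has $W(x_u,x_u)>0$. If summing out the spins of some closed vertices of a good gadget gives another gadget, then the latter is good.

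\textit{Fields.} Start from a natural gadget. At each $u$ with $h(x_u)\ne0$, attach a path of $k(u)$ closed vertices of type $x_u$, with couplings $J_0$. The result is natural. Summing out a path of $k$ vertices adds $z_k$ to the field at $u$, where
\[
z_0=0,\qquad z_{k+1}=\operatorname{artanh}\bigl(\tanh J_0\,\tanh(h(x_u)+z_k)\bigr).
\]
This recursion is an injective strict contraction and $z_1\ne z_0$. So the $z_k$ are bounded and distinct. The lengths $k(u)$ can be chosen independently, and we apply Lemma \ref{lem:vitali} one vertex at a time. This proves the proposition when all couplings lie in $\supp\rho$.

\textit{Couplings.} Replace each edge $uv$ by a path with couplings $J_0$ and $k(uv)$ closed interior vertices carrying their natural fields. If $h$ vanishes at the type of an endpoint, give the interior vertices that type. Summing out $k$ such vertices gives a coupling $j_k$ with $\tanh j_k=\tanh^{k+1}J_0$, and no fields.

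Otherwise give the interior vertices the type $x_u$. Summing them out gives a positive $2\times2$ matrix, which can be written as $C\exp(j_k\sigma_u\sigma_v+b_k\sigma_u+b'_k\sigma_v)$. It is a product of invertible transfer matrices, so $j_k\ne0$. By the Perron--Frobenius theorem, $j_k\to0$. In this case the first part of the proof lets us choose the fields at both $u$ and $v$ freely, so we can cancel $b_k$ and $b'_k$.

Hence the gadget with the desired fields is good whenever each coupling lies in a certain bounded infinite set. Apply Lemma \ref{lem:vitali} one edge at a time.
\end{proof}

\subsection{Proof of Theorem \ref{thm:clt}}\label{sec:clt}

We first prove a general criterion, which is used again in the applications. For a gadget $\tau$ with a distinguished edge $e$, let $\tau-e$ be the forest obtained by deleting $e$.

\begin{prop}\label{prop:clt}
Let $F$ be an isomorphism-invariant function of finite marked multigraphs that does not depend on the times. Assume the following.
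\begin{enumerate}
\item[(a)] $|D_eF|\le C(1+|J_e|)$.
\item[(b)] There is a deterministic continuous function $\cD(\tau,e)$ of a natural gadget with a distinguished edge such that, for every $t\in(0,1)$ and every vertex sequence,
\[
\E\bigl[F(G\oplus\tau)-F(G\oplus(\tau-e))\,\big|\,G_t\bigr]\longrightarrow\cD(\tau,e)\quad\text{in }L^1,
\]
uniformly on compact sets of natural gadgets of any given shape.
\end{enumerate}
Then $N^{-1}\Var F(G)\to\varsigma^2<\infty$ and $N^{-1/2}(F(G)-\E F(G))\xrightarrow{d}\mathcal N(0,\varsigma^2)$. If $F$ is also additive over components and $F(\tau)\ne F(\tau-e)$ for some natural gadget, then $\varsigma>0$.
\end{prop}

\begin{proof}
Put $\gamma_t(e)=\E[D_eF\mid G_t]$, and let $\|\cdot\|_N$ be the norm of $L^2(\nu_N/N)$. By (a), $\|\gamma_t\|_N\le C$.

\smallskip
\textit{Step 1: reduction.} It suffices to show that, for each $t\in(0,1)$,
\begin{equation}\label{eq:qv}
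\|\gamma_t\|_N^2\xrightarrow{P}v(t)
\end{equation}
for a constant $v(t)$. Indeed, \eqref{eq:mart} then gives $N^{-1}\Var F\to\varsigma^2=\int_0^1v(t)\,\dd t$. For $\theta\in\R$, put
\[
\Theta_N=\int_0^1\!\!\int\Bigl(e^{i\theta\gamma_t(e)/\sqrt N}-1-\frac{i\theta\gamma_t(e)}{\sqrt N}\Bigr)\nu_N(\dd e)\,\dd t.
\]
By (a) and the finite second moment of $\rho$, the variables $\Theta_N$ are uniformly bounded and
\[
\Theta_N=-\frac{\theta^2}2\int_0^1\|\gamma_t\|_N^2\,\dd t+o(1)\xrightarrow{P}-\frac{\theta^2\varsigma^2}2 .
\]
The exponential martingale associated with \eqref{eq:mart} gives $\E\exp(i\theta(F-\E F)/\sqrt N-\Theta_N)=1$. The CLT follows.

\smallskip
\textit{Step 2: forgetting one layer of edges.} Fix $t$ and $e=(u,v,J)$. Apply the variance formula \eqref{eq:mart} to $g=D_eF$. By Jensen's inequality its integrand is nondecreasing in $s$. Keeping only $s\ge t$, we get
\begin{equation}\label{eq:influence}
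\int\E\bigl(D_{e'}\gamma_t(e)\bigr)^2\,\nu_N(\dd e')\le\frac{\Var(D_eF)}{1-t}\le\frac{C(1+|J|)^2}{1-t}.
\end{equation}

Let $U_r$ be the set of vertices within distance $r$ of $\{u,v\}$ in $G_t$, with $U_{-1}=\emptyset$. Let $\mathcal E_r$ be the set of possible edges that meet $U_r$ but not $U_{r-1}$. For each realization of $G_t$, the sets $\mathcal E_0,\mathcal E_1,\ldots$ are disjoint.

Let $\mathcal H_r$ be the $\sigma$-field generated by the edges of $G_t$ that meet $U_{r-1}$. It determines $U_r$. These edges are revealed by a breadth-first exploration, so given $\mathcal H_r$ the edges of $G_t$ that avoid $U_{r-1}$ still form a Poisson process with intensity $t\nu_N$. Let $\mathcal K_r$ be generated by $\mathcal H_r$ and the edges of $G_t$ that avoid $U_r$, and put $\gamma_{t,r}(e)=\E[D_eF\mid\mathcal K_r]$. Given $\mathcal K_r$, the only randomness left in $G_t$ is the Poisson process on $\mathcal E_r$. The Poincar\'e inequality gives
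\[
\E\bigl(\gamma_t(e)-\gamma_{t,r}(e)\bigr)^2\le\E\int_{\mathcal E_r}\bigl(D_{e'}\gamma_t(e)\bigr)^2\nu_N(\dd e').
\]
Sum over $r$, use \eqref{eq:influence}, and integrate over $e$. With $\eps_{N,r}=\E\|\gamma_t-\gamma_{t,r}\|_N^2$, this yields
\begin{equation}\label{eq:layers}
\sum_{r\ge0}\eps_{N,r}\le\frac C{1-t}.
\end{equation}

\smallskip
\textit{Step 3: the limit for fixed $r$.} Let $\tau_r(e)$ consist of $e$ and the edges revealed by $\mathcal H_r$. Give openness $1-t$ to the vertices of $U_{r-1}$ and openness $1$ to those of $U_r\setminus U_{r-1}$. Consider the event that $\tau_r(e)$ is a tree with at most $M$ vertices, with $|J|\le M$ and $W\ge1/M$ on all its edges. By local convergence, the $\mathbb P\otimes(\nu_N/N)$-measure of its complement tends to zero as $N\to\infty$ and then $M\to\infty$. On this event, $\tau_r(e)$ lies in a compact set of natural gadgets.

Condition on $\mathcal H_r$. The graph $G^{\rm out}$ induced by $G$ on $V_N\setminus U_r$ is the Poisson model on that vertex set, and $\mathcal K_r$ additionally reveals exactly $G_t^{\rm out}$. The edges of $G$ between $U_r$ and its complement are Poisson, with the intensities prescribed by the openness of $\tau_r(e)$. An unrevealed edge with both ends in $U_r$ occurs with probability $O(|U_r|^2/N)$. Apart from that event, $G$ with $e$ added has the law of $G^{\rm out}\oplus\tau_r(e)$.

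We can therefore apply (b), which is uniform over deletions of at most $M$ vertices. Set $\cD=0$ when $\tau_r(e)$ is not a gadget. Using (a) for domination, we obtain
\[
\E\bigl\|\gamma_{t,r}-\cD(\tau_r(\cdot),\cdot)\bigr\|_N^2\longrightarrow0.
\]
For all but $o_P(N^2)$ pairs $(u,v)$, the balls of radius $r$ around $u$ and $v$ in $G_t$ are disjoint trees. Local convergence of $G_t$ and continuity of $\cD$ now give
\begin{equation}\label{eq:vr}
\|\gamma_{t,r}\|_N^2\xrightarrow{P}v_r(t):=\frac c2\,\E\bigl[W(x_o,x_{o'})\,\cD(\tau_{t,r},oo')^2\bigr].
\end{equation}
Here $\tau_{t,r}$ consists of two independent copies of $\cT(tc)$, cut at depth $r$, whose roots $o,o'$ are joined by an edge with coupling drawn from $\rho$. Its openness is $1$ at depth $r$ and $1-t$ elsewhere.

\smallskip
\textit{Step 4: proof of \eqref{eq:qv}.} From any subsequence, extract a further one along which $\eps_{N,r}\to\eps_r$ for every $r$. By \eqref{eq:layers}, $\eps_r\to0$. Along this subsequence,
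\[
\limsup_N\E\Bigl|\|\gamma_t\|_N-\sqrt{v_r(t)}\Bigr|\le\sqrt{\eps_r}.
\]
Hence $v_r(t)$ converges to some $v(t)$, and \eqref{eq:qv} holds along the subsequence. The numbers $v_r(t)$ do not depend on the subsequence, so \eqref{eq:qv} holds for the full sequence.

\smallskip
\textit{Step 5: positivity.} Let $\Delta=F(\tau)-F(\tau-e)\ne0$. By additivity, $\Delta$ is the value of $\cD$ when all vertices are closed, so it is continuous in the marks. For each $t\in(0,1)$, there is a set of $\mathbb P\otimes(\nu_N/N)$-measure bounded below on which $e$ and the $G_t$-components of its endpoints form a tree close to $\tau$. Given $G_t$, a later edge meets this tree with probability at most $C(1-t)$. So $|\gamma_t(e)|\ge|\Delta|/2$ on that set when $t$ is close to $1$. Thus $v(t)>0$ for all such $t$, and $\varsigma>0$.
\end{proof}

We apply the criterion to $F=\log Z$. Condition (a) is clear. Let $e=uv$ have coupling $J$, and let $\tau(j)$ be $\tau$ with this coupling replaced by $j$. Then
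\begin{equation}\label{eq:integrate}
F(G\oplus\tau)-F(G\oplus(\tau-e))=\int_0^J\la\sigma_u\sigma_v\ra_{G\oplus\tau(j)}\,\dd j.
\end{equation}
Each $\tau(j)$ is good by Proposition \ref{prop:good}. In \eqref{eq:good}, take $\Xi$ to be the sign of
\[
\E\bigl[\la\sigma_u\sigma_v\ra_{G\oplus\tau(j)}\,\big|\,G_t\bigr]-\Lambda(\tau(j),\sigma_u\sigma_v).
\]
This shows that the displayed difference tends to zero in $L^1$. So the convergence in (b) holds with $\cD(\tau,e)=\int_0^J\Lambda(\tau(j),\sigma_u\sigma_v)\,\dd j$. Equicontinuity gives the continuity of $\cD$ and the uniformity.

Conditions (a) and (b) are preserved by linear combinations, and $\sum_eg(J_e)$ satisfies them trivially. The Cram\'er--Wold device and polarization give the joint CLT and the convergence of the covariances.

For positivity, choose $x$ with $W(x,x)>0$ and $J_0\in\supp\rho\setminus\{0\}$, and use only this type and this coupling. Put $m_0=\tanh h(x)$. Joining an isolated vertex to a vertex of magnetization $m'$ changes $F$ by $\log(\cosh J_0+m_0m'\sinh J_0)$. If $m_0=0$, this is positive. If $m_0\neq0$, an isolated vertex and an endpoint of an isolated edge have different magnetizations, so at least one of the two corresponding changes is nonzero. Hence $\Sigma_{aa}>0$. \qed

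\subsection{Proof of Theorem \ref{thm:overlap}}\label{sec:overlap}

We work first with the Poisson model $G$ on $[N]$. Fix $n,p\ge1$, $t<1$, and a Lipschitz function $f$ of $(R_{\ell,\ell'})_{\ell,\ell'\le n}$ with $|f|\le1$. Put $\Xi=f\cdot\mathbf 1\{G_t\text{ is simple}\}$. For a tuple $I=(i_1,\ldots,i_p)$ of distinct vertices and $b\in\{0,1\}^p$, define
\[
P(\sigma)=\sigma_{i_1}\cdots\sigma_{i_p},\qquad Q(\sigma)=\exp\Bigl(2\sum_{j\le p}b_j\sigma_{i_j}\Bigr).
\]
Let $G^I$ be the graph induced on $[N]\setminus I$. Computing $\Xi$ from $G^I$ and its spins changes the expectations below by $O(1/N)$, and gives a test sequence for $G^I$.

Consider the following star gadget. Its leaves are $i_1,\ldots,i_p$, with their own types, openness $1$, and fields $h(x_{i_j})+b_j$. Its center is closed, has type $x_{i_1}$ and field $\frac12\log z$ for some $z>0$, and is joined to $i_j$ by the coupling $b_j$. Since $W$ and $h$ vanish nowhere, this gadget is good by Proposition \ref{prop:good}.

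With probability $1-O(1/N)$, the graph $G$ has no edge inside $I$. So attaching the leaves alone to $G^I$, with their natural fields, reproduces $G$ up to this error. Summing over the central spin shows that the rest of the star tilts the Gibbs measure of $G$ by the factor $1+zQ$. Thus \eqref{eq:good} gives, for $O\in\{1,P\}$ and each $z>0$,
\begin{equation}\label{eq:star}
\E\,\frac{\bigl\la\Xi\,O(\sigma^1)\prod_{\ell\le n}(1+zQ(\sigma^\ell))\bigr\ra_G}{\la1+zQ\ra_G^n}=\Lambda_O(z)\,\E\la\Xi\ra_{G^I}+o(1).
\end{equation}
This is uniform in $I$, since $\cX^p$ is compact. The function $\Lambda_O$ depends continuously on the types $x_I$ and does not depend on $\Xi$. Clearly $\Lambda_1=1$.

The left side of \eqref{eq:star} has uniformly bounded second derivative in $z\in[0,1]$. Hence \eqref{eq:star} extends to $z=0$ and may be differentiated there. The case $O=1$, $z=0$ gives $\E\la\Xi\ra_{G^I}=\E\la\Xi\ra_G+o(1)$. For $O=P$, the derivative at zero gives
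\[
\E\Bigl\la\Xi\,P(\sigma^1)\Bigl(\sum_{\ell\le n}Q(\sigma^\ell)-nQ(\sigma^{n+1})\Bigr)\Bigr\ra_G=\Lambda_P'(0)\,\E\la\Xi\ra_G+o(1).
\]
The left side is linear in $Q$. As $b$ ranges over $\{0,1\}^p$, the functions $Q$ span all functions of $\sigma_{i_1},\ldots,\sigma_{i_p}$. We may therefore replace $Q$ by $P$, and $\Lambda'_P(0)$ by another continuous function of $x_I$ that does not depend on $\Xi$.

Now average over $I$. The average of $P(\sigma^1)P(\sigma^\ell)$ is $R_{1,\ell}^p+O(1/N)$. So there is a constant $q_p$, independent of $n$, $f$ and $t$, such that
\begin{equation}\label{eq:GGN}
\E\Bigl\la\Xi\Bigl(nR_{1,n+1}^p-\sum_{\ell=2}^nR_{1,\ell}^p-q_p\Bigr)\Bigr\ra_G\longrightarrow0.
\end{equation}
The probability that $G_t$ is simple and $G$ is not is at most $C(1-t)$. Letting $t\to1$ and using (P1), we obtain \eqref{eq:GGN} for $G_N$ with $\Xi=f$.

The case $n=1$, $f=1$ shows that $\E\la R_{1,2}^p\ra\to q_p$ for every $p$. Hence $R_{1,2}$ converges in law to some $\zeta$. Every subsequential limit of the array is positive semidefinite, has unit diagonal, is invariant in law under permutations of the replicas, and satisfies \eqref{eq:GG}. Any such array is ultrametric by Panchenko's theorem \cite{PanU}. It is also nonnegative, and its law is determined by the law of its $(1,2)$ entry \cite[Chapter 2]{PanB}. So all subsequential limits coincide. \qed

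\subsection{Proof of Theorem \ref{thm:field}}\label{sec:field}

The joint law of the replicas is invariant under relabeling of the vertices. We may therefore replace $\sigma_i^\ell$ by $\sigma^\ell_{\pi(i)}$, where $\pi$ is an independent uniform permutation. Condition on the replicas. A finite linear combination $\sum_{\ell}\sum_{k\ge1}a_{\ell k}\eta_N^\ell(\mathsf c_k)$ then has the form $\sum_iA(i,\pi(i))$ with $\max|A|=O(N^{-1/2})$. Its mean is zero, and by convergence of Riemann sums its variance is
\[
\sum_k\sum_{\ell,\ell'}a_{\ell k}a_{\ell'k}\bigl(R_{\ell,\ell'}-\bar\sigma^\ell\bar\sigma^{\ell'}\bigr)+o(1).
\]
By Hoeffding's combinatorial CLT \cite{Hoe}, such a sum is asymptotically normal along any sequence on which the variance has a positive limit. If the variance tends to zero, so does the sum. Together with Theorem \ref{thm:overlap} and $\bar\sigma^\ell\to m$, this gives joint convergence of the coefficients $\eta_N^\ell(\mathsf c_k)$ to the $g_k^\ell$. It also shows that $R^\infty-m^2$ is positive semidefinite.

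We have $\eta_N(\mathsf c_0)=0$. The variance formula for permutation sums gives
\[
\E\la\eta_N(\mathsf c_k)^2\ra\le\frac1{N-1}\sum_{i=1}^N\mathsf c_k(i/N)^2\le4\qquad\text{for all }k.
\]
So the modes $k>M$ contribute at most $4\sum_{k>M}(1+\pi^2k^2)^{-s}$ to the expected squared norm, uniformly in $N$. This proves convergence in $(H^{-s})^n$.

Finally, the quenched laws are tight because their means are. For bounded continuous $f_1,\ldots,f_n$, we have shown that $\E\prod_\ell\la f_\ell(\eta_N)\ra\to\E\prod_\ell\int f_\ell\,\dd\mathcal M$. These moments determine the law of a random probability measure. \qed

\appendix

\section{Proofs of Theorems \ref{thm:ground} and \ref{thm:count}}

In both cases we verify the hypotheses of Proposition \ref{prop:clt} and then use (P2).

\subsection{Proof of Theorem \ref{thm:ground}}\label{sec:ground}

Let $F=\max_\sigma(-H)$, which satisfies (a), and let $\varrho$ be the density of $\rho$. As a function of one coupling $J_{uv}$, $F$ is convex and piecewise linear. Wherever it is differentiable, its derivative equals $\sigma^*_u\sigma^*_v$ for every ground state $\sigma^*$. In particular, this product is almost surely well defined on every edge of $G$.

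We first show that Proposition \ref{prop:trees} holds with $\sigma=\sigma^*$ for functions of the form $f=f_0\,\sigma_u\sigma_v$. Here $uv$ is an edge of $\tau$ and $f_0$ depends only on the marks. Replace $\log\sum_\sigma\exp$ by $\max_\sigma$ in the definition of $\Phi$. Lemma \ref{lem:interp} holds with $b=\int|J|\,\dd\rho$: multiply the exponent by $\beta$, divide the inequality by $\beta$, and let $\beta\to\infty$. The proof of Lemma \ref{lem:cont} is unchanged, and so is the existence of $\varphi_0$.

Only \eqref{eq:signs} needs a substitute. Take the red graph as $\cB_m$, and average over its couplings as well as over the signs. Switch on the perturbation one component $K$ at a time. The term $\eps s_KO_K$ shifts the vector $\mathbf J$ of couplings in $K$ by $\eps s_K\mathbf g$, where $\|\mathbf g\|_1\le C$ and $\mathbf g$ depends only on the marks of $K$. Given all other randomness, the maximum has the form
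\[
\Psi(\mathbf J)=\max_{\omega\in\{-1,1\}^{E(K)}}(a_\omega+\omega\cdot\mathbf J).
\]
The average change $\frac12\Psi(\mathbf J+\eps\mathbf g)+\frac12\Psi(\mathbf J-\eps\mathbf g)-\Psi(\mathbf J)$ is at most $C|\eps|$. It vanishes unless two of the at most $2^L$ affine functions are within $C|\eps|$ of each other at $\mathbf J$. This has probability at most $C|\eps|$, because $\varrho$ is bounded. Summing over $K$ gives
\[
\E\bigl[\Phi(\cB_m,\eps\mathbf s)-\Phi(\cB_m,0)\bigr]\le C\eps^2|\cB_m|.
\]
The difference inside the expectation is at most $C_0|\eps||\cB_m|$ in absolute value. So bounded convergence and Lemma \ref{lem:cont} give \eqref{eq:key}, with right side $\varphi_0+C\eps^2+o(1)$. Since $\eps\sum_KO_K(\sigma^*)$ is at most the perturbed maximum minus the unperturbed one, we get $N^{-1}\sum_KO_K(\sigma^*)\to y$. Steps 3 and 4 preserve the form of $f$ and apply without change.

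Next let $\tau$ be natural, with a distinguished edge $e=uv$ of coupling $J$. Follow the proof of Lemma \ref{lem:natural} with $\Xi=\Xi(G_t)$ and $O=\sigma^*_u\sigma^*_v$. Take $\psi$ to be the product of a localizing function of the other marks and
\[
\psi_1(J_e)=\frac{\operatorname{sgn}(J)\,\mathbf 1\{J_e\text{ lies between }0\text{ and }J\}}{\varrho(J_e)}.
\]
This choice is allowed for the following reason. We have $\psi_1\in L^1(\rho)$, and by the Mecke formula, replacing it by a bounded continuous $\tilde\psi_1$ changes $Y_N$ by at most $C\|\psi_1-\tilde\psi_1\|_{L^1(\rho)}$ in $L^1$.

In the Mecke computation, integration of $\psi_1O$ against $\rho(\dd J_e)$ produces the increment of $F$ due to $e$, as in \eqref{eq:integrate}. This increment is equicontinuous in the remaining marks, so the localization works as before. We obtain a number $\cD(\tau,e)$ such that
\[
\E\bigl[\Xi\cdot\bigl(F(G\oplus\tau)-F(G\oplus(\tau-e))-\cD(\tau,e)\bigr)\bigr]\longrightarrow0.
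\]
Choosing $\Xi$ to be a sign and using equicontinuity gives (b). Joining two isolated vertices of the same type by a sufficiently small nonzero coupling changes $F$. So the limiting variance is positive.

If $J_e\le0$ for all $e$, the maximum cut weight is $\frac12(F+\sum_e|J_e|)$, with $F$ computed at $h=0$. It therefore satisfies (a) and (b). It increases by $|J|$ when two isolated vertices are joined, so its limiting variance is positive too. \qed

\subsection{Proof of Theorem \ref{thm:count}}\label{sec:count}

Give every edge of $G$ the dummy mark $J=-1$. Adding the edge $uv$ changes the free energy by $\log(1-\la\mathsf k(\sigma_u,\sigma_v)\ra)$, where
\begin{align*}
\mathsf k(a,a')&=aa'&&\text{for the hard-core model, with spins in }\{0,1\},\\
\mathsf k(a,a')&=(1-e^{-\beta})\mathbf 1\{a=a'\}&&\text{for the Potts model.}
\end{align*}
In both models $\la\mathsf k\ra$ is bounded away from $1$. For the hard-core model this follows by conditioning on all spins except $\sigma_u$, and it remains true under the perturbation $\sum_K\eps_KO_K$ with bounded $\eps_K$. So the increments are bounded, which gives (a) and Lemma \ref{lem:cont}.

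Moreover, $\la\mathsf k(\sigma_u,\sigma_v)\ra$ is positive semidefinite in $(u,v)$, and $\log(1-x)=-\sum_{k\ge1}x^k/k$. So the proof of Lemma \ref{lem:interp} applies with $b=0$. Proposition \ref{prop:trees} and Lemmas \ref{lem:natural} and \ref{lem:vitali} use nothing else about the model. It remains to replace Proposition \ref{prop:good} and \eqref{eq:integrate} for the distinguished edge $e=uv$ of a natural gadget. All vertices added below are closed and have type $x_u$.

\textit{Potts model.} Let $\tau(j)$ have the weight $\exp(j\mathbf 1\{\sigma_u=\sigma_v\})$ on $e$. Subdividing $e$ by $k$ vertices and summing them out gives a weight proportional to
\[
1+w^{k+1}\bigl(q\mathbf 1\{\sigma_u=\sigma_v\}-1\bigr),\qquad w=\frac{e^{-\beta}-1}{e^{-\beta}+q-1}\in(-1,0).
\]
So $\tau(j)$ is good for a bounded infinite set of $j$, and hence for all $j$. The increment due to $e$ equals $-\int_{-\beta}^0\la\mathbf 1\{\sigma_u=\sigma_v\}\ra_{G\oplus\tau(j)}\,\dd j$. This gives (b) as in Section \ref{sec:clt}.

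\textit{Hard-core model.} Let $\tau(j)$ have the weight $e^{j\sigma_u\sigma_v}$ on $e$. A pendant path of $k$ vertices at $u$ or $v$ multiplies the fugacity there by $r_k$, where $r_0=1$ and $r_{k+1}=1/(1+\lambda r_k)$. These numbers are distinct and lie in $[1/(1+\lambda),1]$. By Lemma \ref{lem:vitali}, the fugacities at $u$ and $v$ may therefore be chosen freely.

Subdividing $e$ by $k\ge1$ vertices gives a positive invertible $2\times2$ matrix. Up to changes of these two fugacities, it is proportional to $e^{j_k\sigma_u\sigma_v}$, with $j_k\ne0$ and $j_k\to0$. Hence $\tau(j)$ is good for all real $j$. The increment due to $e$ equals $-\int_{-\infty}^0\la\sigma_u\sigma_v\ra_{G\oplus\tau(j)}\,\dd j$, and the integrand is at most $\lambda e^j$. Dominated convergence gives (b).

In both models, joining two isolated vertices strictly decreases the free energy. So the limiting variance is positive. \qed

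\section{Some Technical Results}

We use the notation of Section \ref{sec:local}. The first lemma is the interpolation inequality of \cite{FL,GT,BGT}, applied on top of an arbitrary base. Put
\[
b=\int\log\cosh J\,\rho(\dd J),\qquad\Gamma(\cB)=\frac{(1-\alpha)c\,b}{2|\cB|}\sum_{u,v\in\cB}W(x_u,x_v).
\]

\begin{lemma}\label{lem:interp}
If $\cB$ is the disjoint union of bases $\cB_1,\ldots,\cB_M$, then for all $\mathbf e$,
\[
\Phi(\cB,\mathbf e)-\Gamma(\cB)\ge\sum_{j=1}^M\bigl(\Phi(\cB_j,\mathbf e)-\Gamma(\cB_j)\bigr).
\]
\end{lemma}

\begin{proof}
Interpolate linearly between the Poisson intensity that defines $\sum_j\Phi(\cB_j,\mathbf e)$ and the one that defines $\Phi(\cB,\mathbf e)$. The perturbation depends only on the base, so adding a Poisson edge does not change it. Since $e^{J\sigma_u\sigma_v}=\cosh J\,(1+\sigma_u\sigma_v\tanh J)$, the average effect of adding the edge $uv$ is
\[
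\int\log\la e^{J\sigma_u\sigma_v}\ra\,\rho(\dd J)=b-\sum_{k\ge1}a_k\la\sigma_u\sigma_v\ra^k,\qquad a_k=\frac1k\int(-\tanh J)^k\rho(\dd J).
\]
Assumption \ref{ass}(2) gives $a_k\ge0$ and $\sum_ka_k<\infty$. By the Schur product theorem, the matrix $S_{uv}=W(x_u,x_v)\sum_ka_k\la\sigma_u\sigma_v\ra^k$ is positive semidefinite. The derivative along the interpolation equals
\[
\Gamma(\cB)-\sum_j\Gamma(\cB_j)+\frac{(1-\alpha)c}2\,\E\Bigl[\sum_j\frac1{|\cB_j|}\sum_{u,v\in\cB_j}S_{uv}-\frac1{|\cB|}\sum_{u,v\in\cB}S_{uv}\Bigr].
\]
Write $S$ as a Gram matrix. The Cauchy--Schwarz inequality then shows that the expression in square brackets is nonnegative.
\end{proof}

\begin{lemma}\label{lem:cont}
Let $(\cB_m,\mathbf s_m)$ and $(\cB'_m,\mathbf s'_m)$ be balanced, with $|\cB'_m|/|\cB_m|\to1$. For every fixed $\eps$,
\[
\Phi(\cB_m,\eps\mathbf s_m)-\Phi(\cB'_m,\eps\mathbf s'_m)=o(|\cB_m|).
\]
\end{lemma}

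\begin{proof}
Write $n=|\cB_m|$ and fix $\delta>0$. By regularity, there is a compact family of finite marked trees with the following property for large $m$. In either base, the components outside the family contain at most $\delta n$ vertices, and their couplings have absolute values summing to at most $\delta n$.

Partition the signed trees of the family into finitely many cells whose boundaries have limiting measure zero. Choose the cells so that the trees in one cell have the same shape and sign, and so that their couplings, fields, functions $O_K$ and functions $W(x_u,\cdot)$ agree to within $\delta$. The numbers of components of the two bases in each cell differ by $o(n)$. We match the components cell by cell.

Now delete the unmatched components, together with the Poisson edges that meet them. This changes each expected free energy by at most $C\delta n+o(n)$. On the matched vertices, the two base Hamiltonians, including the perturbations, differ by at most $C\delta n$. The two Poisson intensities differ in total mass by at most $C\delta n+o(n)$, and each Poisson edge changes the free energy by at most $\int|J|\,\dd\rho$ on average. So the two sides differ by at most $C\delta n+o(n)$, and $\delta$ was arbitrary.
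\end{proof}

\end{document}
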